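# Non-nef loci equal restricted base loci over every excellent base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-nef locus and the restricted base locus of an $\mathbb R$-Cartier divisor coincide on every normal integral scheme projective over an excellent base. This settles the conjecture of Boucksom–Broustet–Pacienza over every field, and Iwane's relative version of it. There is no hypothesis on the characteristic or the dimension of the base, and none on the singularities beyond normality.

## 1. Introduction

Let $f:X\to S$ be a projective surjective morphism of integral excellent schemes, with $X$ normal. Let $D$ be an $\mathbb R$-Cartier $\mathbb R$-divisor on $X$. The two loci we study are local on $S$ [Iw, §3], so we recall them for affine $S$.

For a $\mathbb Q$-Cartier divisor $D'$, let $\mathbf B(D')$ be its stable base locus. For a valuation $v$ centered on $X$, put $v\|D'\|=\inf\{v(G):0\le G\sim_{\mathbb Q}D'\}$. Define
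$$\mathbf B_-(D/S)=\bigcup_A\mathbf B(D+A),\qquad v_{\rm num}(D/S)=\sup_A\, v\|D+A\|,$$
where $A$ runs over the ample $\mathbb R$-divisors with $D+A$ $\mathbb Q$-Cartier. If $D$ is $f$-pseudo-effective, $\operatorname{NNef}(D/S)$ is the union of the closures of the centers of the divisorial valuations with $v_{\rm num}(D/S)>0$. Otherwise it is $X$.

Boucksom, Broustet and Pacienza conjectured that the two loci agree when $S$ is the spectrum of a field [BBP, Conjecture 2.7]. Iwane conjectured this for every excellent $S$ [Iw, Conjecture 1.2].

### Previously known results

Equality for all $D$ was known in the following cases.

* Over a field of characteristic zero: for smooth $X$ (Nakayama [Na]; see also [ELMNP]) and for $X$ of klt type (Cacciola–Di Biagio [CD]).
* Over a field of characteristic $p$: for smooth $X$ (Mustață [Mus]) and for strongly $F$-regular $X$ (Sato [Sa], Murayama [Mur]).
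* For regular $X$ over a complete local domain of mixed characteristic (Hacon–Lamarche–Schwede [HLS]).
* For $\dim X\le2$, and in relative versions of the klt and strongly $F$-regular cases [Iw].
* For $S$ a Dedekind scheme of characteristic zero, when every non-closed point of $X$ is of klt or BCM-regular type. This is the main theorem of [Iw].

There are also results for adjoint divisors, due to [BBP] and to Tsakanikas–Xie. This summary rests on [Iw] and on my recollection of the literature. I know of no earlier proof for arbitrary normal singularities, even over $\mathbb C$.

### New results

**Theorem A.** *Let $f:X\to S$ be a projective surjective morphism of integral excellent schemes, with $X$ normal. For every $\mathbb R$-Cartier $\mathbb R$-divisor $D$ on $X$,*
$$\operatorname{NNef}(D/S)=\mathbf B_-(D/S).$$

More precisely, a single real valuation, divisorial or not, is enough to detect the restricted base locus.

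**Theorem B.** *Let $X$ be a normal integral scheme projective over an excellent ring. Let $D$ and $A$ be Cartier divisors, with $A$ ample. Let $v$ be a real valuation of $K(X)$ with center $x\in X$. If $v\|D\|=0$, then $x\notin\mathbf B(D+\varepsilon A)$ for every rational $\varepsilon>0$.*

Both follow from a local theorem. For a ring $R$, let $\operatorname{Val}(R)$ be the set of *semivaluations* $v:R\to[0,\infty]$. These are the maps with $v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$ and $v(a+b)\ge\min(v(a),v(b))$. With pointwise convergence, $\operatorname{Val}(R)$ is a compact Hausdorff space.

**Theorem C.** *Let $(R,\mathfrak m)$ be a complete normal Noetherian local domain and $0\ne h\in\mathfrak m$. Let $X$ be the normalized blow-up of an ideal containing a power of $h$. Let $E$ be an effective Cartier divisor on $X$ supported in $\{h=0\}$, and put $\mathfrak I_m=H^0(X,\mathcal O_X(-mE))\subset R$. Then*
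$$\Phi(v)=\inf_{m\ge1}\frac{v(\mathfrak I_m)}m$$
*is continuous on $\{v\in\operatorname{Val}(R):v(h)<\infty\}$.*

### Method and credit

Theorem C is a local form of the "continuity of envelopes" problem of Boucksom–Favre–Jonsson and Boucksom–Jonsson [BFJ, BJ], and we use their language of model functions and envelopes.

We first prove it when $R[1/h]$ is regular. That step adapts the Hochster–Huneke argument on symbolic powers [HH2] and the Iyengar–Takahashi method for annihilating cohomology [IT].

The main new step is in §§5–6. We make $R$ Galois over a regular ring and average over the inertia group of a component of the discontinuity locus. Gluing the average to the original envelope shows that the largest jump $\delta$ satisfies $\delta\le(1-1/d)\delta$, where $d$ is the order of the group. The strategy was suggested by the Fornæss–Narasimhan theorem on plurisubharmonic functions on singular spaces [FN], which we do not use.

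## 2. Conventions and quoted results

Schemes are Noetherian and separated, and complete local rings are Noetherian.

A *semivaluation on a scheme* $Y$ consists of a point $\xi\in Y$, its *support*, and a real valuation $v$ of $\kappa(\xi)$ that has a center on $\overline{\{\xi\}}$. For a coherent ideal $\mathfrak a$, or a section $s$ of a line bundle, the numbers $v(\mathfrak a),v(s)\in[0,\infty]$ are computed in the local ring at the center.

The base ideal of a line bundle $M$ is written $\mathfrak b(M)$. We put $v\|M\|=\inf_k v(\mathfrak b(M^k))/k$, so that $v\|M^m\|=m\,v\|M\|$.

Besides standard facts on excellence, integral closure, valued fields and ampleness, we use four results.

**(Q1) Cohen–Gabber** [ILO, Exp. VI]. A complete local domain is finite over a complete regular local subring, with separable extension of fraction fields.

**(Q2) Big Cohen–Macaulay algebras** [HH1, An]. A complete local domain $(R,\mathfrak m)$ has an algebra $B$ with $\mathfrak mB\ne B$ on which every system of parameters is a regular sequence.

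**(Q3) Gabber's weak local uniformization** [ILO, Exp. VII, Thm. 1.1, with the standard form of coverings from Exp. II]. Let $X$ be integral and excellent. There are an integral scheme $Y$, a proper surjective generically finite morphism $Y\to X$, and a finite open cover $Y=\bigcup W_\alpha$, such that each $W_\alpha\to X$ factors through a regular $X$-scheme $U_\alpha$ of finite type.

**(Q4) Inertia** [Ra, Ch. X]. Let a finite group $\Gamma$ act on a ring $R$. Let $\mathfrak z$ be a prime, and let $I=\{\gamma:\gamma a-a\in\mathfrak z\text{ for all }a\in R\}$ be its inertia group. Then $R^\Gamma\to R^I$ is étale at $\mathfrak z\cap R^I$.

## 3. A uniform estimate for base ideals

The first lemma is of a known type (see [IT], and later work of Dey–Lank–Takahashi and Kimura). We prove the form we need.

**Lemma 3.1.** *Let $R$ be a complete local domain of dimension $d$, and let $c\in R$ be such that $R[1/c]$ is regular. There is $l\ge1$ such that $c^l\operatorname{Tor}^R_i(N,N')=0$ for all $i>d$, all finite modules $N$, and all modules $N'$.*

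*Proof.* Call an ideal *good* if one power of $c$ works for all finite $N$ killed by that ideal. Products of good ideals are good, and so is any ideal containing a good ideal. Suppose that $(0)$ is not good, and let $\mathfrak p$ be maximal among the ideals that are not good. Then $\mathfrak p$ is prime and $c\notin\mathfrak p$. Hence $R_{\mathfrak p}$ is regular, say of dimension $e$.

Put $\bar R=R/\mathfrak p$ and choose $R_0\subset\bar R$ by (Q1). Then $\dim R_0\le d-e$. There are $a_1,a_2,a_3\in R\setminus\mathfrak p$ with the following properties.

1. $a_1$ kills $\operatorname{Tor}^R_{>e}(\bar R,-)$. Indeed, the $e$-th syzygy of $\bar R$ is free at $\mathfrak p$, so multiplication on it by some $a_1\notin\mathfrak p$ factors through a free module.
2. $a_2$ kills $\operatorname{Tor}^{R_0}_{>0}(\bar R,-)$. This follows in the same way, since $\bar R$ is generically free over $R_0$.
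3. For every $\bar R$-module $N$, multiplication by $a_3$ factors $\bar R$-linearly through $\bar R\otimes_{R_0}N$. To see this, clear denominators in the separability idempotent. This gives $\sum x_j\otimes y_j\in\bar R\otimes_{R_0}\bar R$, killed by every $x\otimes1-1\otimes x$, with $\sum x_jy_j\ne0$. Let $a_3$ lift $\sum x_jy_j$, and use the map $n\mapsto\sum x_j\otimes y_jn$.

Let $N$ be a finite $\bar R$-module. Take a free $R_0$-resolution $F$ of $N$ of length at most $d-e$, and put $K=\bar R\otimes_{R_0}F$. By (1), $a_1^{d+1}$ kills $H_i(K\otimes^{\mathbf L}_RN')$ for $i>d$. By (2), $a_2$ kills $H_j(K)$ for $j>0$. The truncation triangle for $K\to H_0(K)$, together with (3), shows that $a=a_1^{d+1}a_2^da_3$ kills $\operatorname{Tor}^R_i(N,N')$ for $i>d$.

The ideal $\mathfrak p+(a)$ is good, say with exponent $l$. Multiplication by $a$ factors as
$$\operatorname{Tor}_i(N,N')\to\operatorname{Tor}_i(aN,N')\to\operatorname{Tor}_i(N,N').$$
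The two kernels are quotients of $\operatorname{Tor}_i((0:_Na),N')$ and $\operatorname{Tor}_{i+1}(N/aN,N')$. For $i>d$ both are killed by $c^l$, and the composite is zero. Thus $c^{2l}$ kills $\operatorname{Tor}_i(N,N')$. So $\mathfrak p$ is good, a contradiction. ∎

**Lemma 3.2.** *Let $R,c,l$ be as in Lemma 3.1. Let $\xi_1,\dots,\xi_r\in\operatorname{Frac}R$, and put $J=\{a\in R:a\xi_i\in R\text{ for all }i\}$. Suppose that $y\in R$ and $k\geq1$ satisfy $y\xi_i^k\in R$ for all $i$. Then $c^{lk}y$ is integral over $J^k$.*

*Proof.* Choose $\sigma$ with $\sigma^k=y$ in an algebraic closure of $\operatorname{Frac}R$. The domain $R[\sigma,\sigma\xi_1,\dots,\sigma\xi_r]$ is finite over $R$, hence complete local. Let $B$ be an algebra over it as in (Q2).

Let $N$ be an $R$-module of finite length, and choose a system of parameters $\underline x$ of $R$ that kills $N$. The Koszul complex gives
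$$N\otimes^{\mathbf L}B/\underline xB\simeq\bigoplus_j(N\otimes^{\mathbf L}B)[j]^{\oplus\binom dj}.$$
So $\operatorname{Tor}_1(N,B)$ is a summand of $\operatorname{Tor}_{d+1}(N,B/\underline xB)$, and is killed by $c^l$.

Write $\xi_i=a_i/b$ and put $J_n=((b)+\mathfrak m^n):(a_1,\dots,a_r)$. The $a_i$ define an injection
$$R/J_n\hookrightarrow\big(R/((b)+\mathfrak m^n)\big)^r$$
with cokernel of finite length. After tensoring with $B$, the class of $\sigma$ lies in the kernel. Therefore $c^l\sigma\in J_nB$.

Since $H^d_{\mathfrak m}(B)\ne0$, Matlis duality gives $\operatorname{Hom}_R(B,\omega_R)\ne0$. The canonical module $\omega_R$ embeds in $R$, so there is a nonzero $R$-linear map $\phi:B\to R$. After precomposing with a multiplication, we may assume $\phi(1)\ne0$. It follows that
$$\phi(1)(c^{lk}y)^j\in J_n^{kj}\qquad\text{for all }j,n.$$
By Artin–Rees, $J_n\subset J+\mathfrak m^{n-n_0}$ for a fixed $n_0$. Krull's intersection theorem now gives $\phi(1)(c^{lk}y)^j\in J^{kj}$ for all $j$. This implies integral dependence. ∎

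**Proposition 3.3.** *Let $Y$ be a normal integral scheme projective over a complete local ring. Let $A$ be an ample, globally generated line bundle on $Y$. There is a coherent ideal $\mathfrak j$, with zero set the non-regular locus of $Y$, having the following property. For every $\varepsilon>0$ there is $a\ge1$ such that*
$$v(\mathfrak b(M\otimes A^a))\le(1+\varepsilon)\big(v\|M\|+v(\mathfrak j)\big)$$
*for every line bundle $M$ and every semivaluation $v$ on $Y$.*

*Proof.* Put $Y_1=Y\times\mathbb P^1$ and $A_1=A\boxtimes\mathcal O(1)$. Let $T_0,T_1$ be the coordinates on $\mathbb P^1$. The section ring $\mathcal R=\bigoplus_{j\ge0}H^0(Y_1,A_1^j)$ is an excellent normal domain, and $\mathcal R_0$ is local. Let $\mathfrak n$ be its homogeneous maximal ideal. The completion $R$ of $\mathcal R_{\mathfrak n}$ is a normal domain.

Choose $e\ge1$ and finitely many nonzero $c_\nu\in H^0(Y,A^e)$ whose common zero set is the non-regular locus. Put $\tilde c_\nu=c_\nu T_0^e\in\mathcal R_e$. The spectrum of $\mathcal R[1/\tilde c_\nu]$ is a $\mathbb G_m$-torsor over a regular scheme. By excellence, $R[1/\tilde c_\nu]$ is regular. Choose $l$ as in Lemma 3.1 for all the $\tilde c_\nu$, and let $\mathfrak j$ be the ideal defined by the $c_\nu^l$.

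Fix $M$, $v$ and $s\in H^0(Y,M^k)$, and suppose that $v(s)/k+v(\mathfrak j)<\beta<\infty$. Pull $M$ back to $Y_1$, and view $v$ on $Y_1$ through the section $T_1=0$. For large $q$, choose generating sections $g_0,\dots,g_r$ of $A_1^q\otimes M^{-1}$ with $v(g_0)=0$. Put $\xi_i=g_i/g_0$. Then
$$J:=\{z\in\mathcal R:z\xi_i\in\mathcal R\text{ for all }i\}=\bigoplus_{j\ge0}g_0\,H^0(Y_1,M\otimes A_1^j).$$
There are no terms with $j<0$, because of the factor $\mathbb P^1$.

The element $y=sg_0^k\in\mathcal R_{kq}$ satisfies $y\xi_i^k\in\mathcal R$. Colon ideals commute with flat extension, and integral dependence descends along faithfully flat maps. Hence Lemma 3.2 shows that $\tilde c_\nu^{\,lk}y$ is integral over $J^k\mathcal R_{\mathfrak n}$.

For $\lambda>0$, the formula $w(\sum z_j)=\min_j(v(z_j)+\lambda j)$ on homogeneous decompositions defines an element of $\operatorname{Val}(\mathcal R_{\mathfrak n})$. So $k\,w(J)\le w(\tilde c_\nu^{\,lk}y)$ for every $\nu$. Thus for some $j\ge0$,
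$$v(\mathfrak b(M\otimes A^j))+\lambda j\le\beta+\lambda le.$$
Take $\lambda=\varepsilon\beta/(le)$. Then $j\le a:=\lceil le(1+\varepsilon)/\varepsilon\rceil$ and $v(\mathfrak b(M\otimes A^j))\le(1+\varepsilon)\beta$. Since $A$ is globally generated, the same bound holds with $a$ in place of $j$. Take the infimum over $k$, $s$ and $\beta$. ∎

## 4. Envelopes

In §§4–6, $(R,\mathfrak m)$ is a complete normal local domain and $0\ne h\in\mathfrak m$.

### Valuation spaces and model functions

Let $Y$ be normal, integral, and projective and surjective over $\operatorname{Spec}R$. Let $V_h(Y)$ be the set of semivaluations on $Y$ with $v(h)=1$. Give it the weakest topology for which $v\mapsto v(\mathfrak a)$ is continuous for every coherent ideal $\mathfrak a$. These functions separate points. The space is covered by the images of closed subsets of $\operatorname{Val}(\mathcal O(U))$, for finitely many affine opens $U$. So it is compact Hausdorff. We write $V_h(R)$ for $V_h(\operatorname{Spec}R)$. The map $V_h(Y)\to V_h(R)$ is continuous and surjective.

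An ideal is *vertical* if it contains a power of $h$. A divisor is *vertical* if it is supported in $\{h=0\}$. A *model* of $Y$ is the normalized blow-up of a vertical ideal. It is isomorphic to $Y$ where $h\ne0$, and has the same space $V_h$.

A *model function* is a $\mathbb Q$-linear combination of functions $v\mapsto v(\mathfrak a)$ with $\mathfrak a$ vertical. Any finitely many of them have the form $v\mapsto v(E)$, for vertical $\mathbb Q$-Cartier divisors $E$ on a common model.

Model functions include the rational constants and are stable under $\min$ and $\max$. They separate points, because $v(\mathfrak a+(h^N))=\min(v(\mathfrak a),N)$. By Stone–Weierstrass, they are uniformly dense in the continuous functions.

For a bounded function $\varphi$, let $\varphi_*$ be its largest lower semicontinuous minorant. It is the supremum of the upward directed family of model functions $g\le\varphi$.

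**Lemma 4.1.** *Let $g$ be a model function on $V_h(Y)$, and let $c$ be a nonzero section of a line bundle on $Y$. There is a constant $C$ such that, for every $m\ge1$ and every section $s$ of any line bundle on $Y$,*
$$v(cs)\ge m\,g(v)\ \text{ for all }v\quad\Longrightarrow\quad v(s)\ge m\,g(v)-C\ \text{ for all }v.$$

*Proof.* Write $g(v)=v(E)$ on a model. Its finitely many vertical prime divisors define points of $V_h(Y)$. Choose an integer $C$ that bounds $v(c)$ at these points. If $s\ne0$ satisfies the hypothesis, then $\operatorname{div}s+C\operatorname{div}h-mE$ has nonnegative coefficients. By normality, a multiple of it is an effective Cartier divisor. So its value at every $v$ is nonnegative. ∎

### The envelope of a continuous function

A *basic function* on $V_h(R)$ is a function $v(\mathfrak a)/m+q$, where $\mathfrak a\subset R$ is vertical, $m\ge1$ and $q\in\mathbb Q$. Basic functions are stable under sums, minima and positive rational multiples.

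For a continuous function $G$, define
$$P(G)=\inf\{\psi:\psi\text{ basic},\ \psi\ge G\}.$$
This is a downward directed infimum. It is bounded and upper semicontinuous. The operator $P$ is monotone and subadditive. It commutes with adding rational constants and with positive rational scaling. In particular, it is $1$-Lipschitz for the supremum norm.

Call a pair $(z,m)$, with $z\in R[1/h]$ and $m\ge1$, *admissible for $G$* if $v(z)\ge mG(v)$ for all $v$. Then
$$P(G)(v)=\inf\{v(z)/m:(z,m)\text{ admissible}\}.$$
One inequality follows by taking generators of $\mathfrak a$. For the other, $\min(v(z)/m,N)$ is basic and dominates $G$ when $N$ is large.

Suppose that $G(v)=v(E)$, with $E$ a vertical Cartier divisor on a model $X$ of $\operatorname{Spec}R$. By normality, $(z,m)$ is admissible exactly when $z\in H^0(X,\mathcal O_X(-mE))$. Hence
$$P(G)(v)=G(v)+v\|\mathcal O_X(-E)\|.\tag{4.1}$$

**Lemma 4.2.** *Let $R'$ be the normalization of $R$ in a finite normal field extension with automorphism group $\Gamma$. Then $r:V_h(R')\to V_h(R)$ is the topological quotient by $\Gamma$, and so is open. Moreover, $P(G\circ r)=P(G)\circ r$ for every continuous $G$.*

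*Proof.* By conjugacy of primes and of valuations in normal extensions, the fibers of $r$ are the $\Gamma$-orbits. A continuous surjection of compact Hausdorff spaces is a quotient map. This proves the first assertion.

The inequality $P(G\circ r)\le P(G)\circ r$ is clear. Conversely, let $(z,m)$ be admissible over $R'$. All conjugates of $z$ are then admissible. Since $R$ is normal, the minimal polynomial $T^n+a_1T^{n-1}+\dots+a_n$ of $z$ has coefficients in $R[1/h]$. Each $(a_i,im)$ is admissible for $G$. Therefore
$$v'(z)\ge\min_i v'(a_i)/i\ge m\,P(G)(r(v'))$$
for every $v'\in V_h(R')$. ∎

**Proposition 4.3.** *If $R[1/h]$ is regular, then $P(G)$ is continuous for every continuous $G$.*

*Proof.* By density, scaling and adding a constant, we may assume $G(v)=v(E)$, with $E$ an effective vertical Cartier divisor on a model $X$. The blown-up ideal gives an effective vertical divisor $F$ such that $A=\mathcal O_X(-F)$ is ample and globally generated. The ideal $\mathfrak j$ of Proposition 3.3 is vertical, so $v(\mathfrak j)$ is bounded on $V_h(R)$.

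Given $\varepsilon$, take $a$ as in that proposition. Consider the basic function
$$\psi_m(v)=\frac1m\,v\big(H^0(X,\mathcal O_X(-mE-aF))\big),$$
where the module of sections is viewed as an ideal of $R$. It dominates $G$. Proposition 3.3 and (4.1) give
$$P(G)\le\psi_m\le G+(1+\varepsilon)(P(G)-G)+\frac{a\,v(F)+(1+\varepsilon)v(\mathfrak j)}m.$$
So $P(G)$ is a uniform limit of continuous functions. ∎

**Lemma 4.4 (gluing).** *Let $\psi\ge\chi\ge\psi'$ be model functions on $V_h(R)$, with $\psi$ and $\psi'$ basic. Suppose that $\chi(v)\in\{\psi(v),\psi'(v)\}$ for every $v$. Then $P(\chi)=\chi$.*

*Proof.* After scaling, represent $\psi,\chi,\psi'$ by vertical Cartier divisors $E_1\ge E\ge E_2$ on a model $X$, with $-E_1$ and $-E_2$ globally generated.

The effective divisors $E_1-E$ and $E-E_2$ have disjoint supports. Otherwise, take a discrete valuation of $K(X)$ centered at a common point and normalize it by $v(h)=1$. It would satisfy $\psi(v)>\chi(v)>\psi'(v)$.

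Let $\ell$ be an integral curve in the closed fiber. If $\ell\not\subset\operatorname{Supp}(E_1-E)$, then $-E\cdot\ell\ge-E_1\cdot\ell\ge0$. Otherwise $\ell$ misses $\operatorname{Supp}(E-E_2)$, and $-E\cdot\ell=-E_2\cdot\ell\ge0$. So $-E$ is nef on the closed fiber.

Take $F\ge0$ vertical with $-F$ ample. For rational $\varepsilon>0$, the divisor $-E-\varepsilon F$ is ample on the closed fiber, hence on $X$. A multiple of it is globally generated, so $P(\chi)(v)\le\chi(v)+\varepsilon v(F)$. Let $\varepsilon\to0$. ∎

## 5. Lower regularization is additive on envelopes

**Lemma 5.1.** *Let $X$ be a model of $\operatorname{Spec}R$. There are a normal integral scheme $Y$, a projective surjection $Y\to X$ with $K(Y)/K(X)$ finite and normal, and finitely many factorizations $Y\to Y_\alpha\to X$, such that:*

* *each $Y_\alpha$ is normal, integral and projective over $R$;*
* *each point of $Y$ maps to a regular point of some $Y_\alpha$.*

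*Proof.* Apply (Q3). After refining the cover, we may assume that the $U_\alpha$ are affine and integral and that the $W_\alpha$ are nonempty. Embed $U_\alpha$ as a dense open subset of a normal projective $X$-scheme $Y_\alpha$. Replace $Y$ by the closure of the graph of the rational maps $Y\dashrightarrow Y_\alpha$. Then apply Chow's lemma, and normalize in a normal closure of $K(Y)/K(X)$. The preimage of $W_\alpha$ still maps into $U_\alpha$. ∎

**Proposition 5.2.** *Let $G_1,\dots,G_d$ be model functions on $V_h(R)$, and put $\varphi_i=P(G_i)$. Then*
$$\Big(\sum_i\varphi_i\Big)_*=\sum_i(\varphi_i)_*.$$

*Proof.* The inequality $\ge$ is clear. After scaling and adding constants, write $G_i(v)=v(E_i)$, with effective vertical Cartier divisors $E_i$ on one model $X$.

Take $Y$ as in Lemma 5.1 and put $R'=H^0(Y,\mathcal O_Y)$. Lemma 4.2 applies to $R\subset R'$. By Zariski's connectedness theorem, $Y\to\operatorname{Spec}R'$ has geometrically connected fibers.

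We pull functions and divisors back to $Y$ without changing notation. Let $\theta_i$ be the lower semicontinuous regularization of $\varphi_i$ taken on $V_h(Y)$.

**Step 1: continuous approximants.** Fix $\varepsilon>0$. We claim that there is a line bundle $H$ on $Y$ such that the continuous functions
$$\psi_{i,m}(v):=G_i(v)+\frac1m\,v\big(\mathfrak b(H(-mE_i))\big)$$
satisfy
$$\psi_{i,m}\le\theta_i+\varepsilon\qquad\text{for all }i,m.\tag{5.1}$$

Choose $\varepsilon'>0$ with $\varepsilon'(\varphi_i-G_i)\le\varepsilon$ for all $i$. Apply Proposition 3.3 with $\varepsilon'$ on each $Y_\alpha$. Let $H$ be the tensor product of the pullbacks of the resulting globally generated bundles $A_\alpha^{a_\alpha}$.

Every $v\in V_h(Y)$ has regular center on some $Y_\alpha$, and then $v(\mathfrak j_\alpha)=0$. So (4.1) gives
$$v\big(\mathfrak b(H(-mE_i))\big)\le(1+\varepsilon')\,m\,(\varphi_i-G_i)(v).$$
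Thus $\psi_{i,m}\le\varphi_i+\varepsilon$. Continuity of $\psi_{i,m}$ gives (5.1).

From now on we regard sections of $H(-mE_i)$ as sections of $H$. With this convention, $m\psi_{i,m}(v)$ is the minimum of $v(s)$ over $s\in H^0(Y,H(-mE_i))$.

**Step 2: a lower bound.** Let $\Omega\subset\{1,\dots,d\}$, and let $g$ be a model function on $V_h(Y)$ with $g\le\sum_{i\in\Omega}\varphi_i$. We claim that there is $C$, independent of $m$, such that
$$g\le\sum_{i\in\Omega}\psi_{i,m}+C/m.\tag{5.2}$$

Since $Y$ is birational over an affine scheme, $H^{-1}$ has a nonzero section $c$. Let $s_i\in H^0(Y,H(-mE_i))$. Then $cs_i\in R'$, and $(cs_i,m)$ is admissible for $G_i$ over $R'$. By Lemma 4.2, $v(cs_i)\ge m\varphi_i(v)$. Therefore
$$v\Big(c^{|\Omega|}\prod_{i\in\Omega}s_i\Big)\ge m\,g(v)\qquad\text{for all }v.$$
Lemma 4.1 gives (5.2).

**Step 3: $\theta_i$ is constant on the fibers of $V_h(Y)\to V_h(R')$.** Take two points over $p\in V_h(R')$. Their valued residue fields embed, over that of $p$, in a common complete algebraically closed real-valued field $K$. So both come from $K$-points of the connected projective scheme $Y_K=Y\times_{R'}K$. Write $v_y\in V_h(Y)$ for the point defined by $y\in Y_K(K)$.

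By connectedness and symmetry, it suffices to prove $\theta_i(v_{y'})\ge\theta_i(v_y)$ when $y$ and $y'$ lie on the same reduced irreducible component $Z$ of $Y_K$.

Let $g\le\varphi_i$ be a model function on $V_h(Y)$. Each $K$-point $z$ extends to a point with values in the valuation ring of $K$. For some fixed $N$, the number $g(v_z)$ depends only on the reduction of that point modulo $h^N$. So $g(v_z)=g(v_y)$ on a neighborhood of $y$ in the valuation topology of $Z(K)$. Such a neighborhood is Zariski dense, because $Z$ is irreducible and $K$ is algebraically closed and nontrivially valued.

Fix $\varepsilon$ and $H$ as in Step 1. The space $H^0(Z,H|_Z)$ is finite dimensional. We can therefore choose $y_1,\dots,y_r$ in this neighborhood such that evaluation at these points is injective on it. Evaluation at $y'$ is then a linear combination of the evaluations at the $y_j$. So there is a constant $C'$ with
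$$v_{y'}(s)\ge\min_jv_{y_j}(s)-C'\qquad\text{for all }s\in H^0(Y,H).$$
Using (5.1), and (5.2) with $\Omega=\{i\}$, we obtain
$$\theta_i(v_{y'})+\varepsilon\ \ge\ \psi_{i,m}(v_{y'})\ \ge\ \min_j\psi_{i,m}(v_{y_j})-\frac{C'}m\ \ge\ g(v_y)-\frac{C+C'}m.$$
Let $m\to\infty$, then let $\varepsilon\to0$, and finally take the supremum over $g$. This completes Step 3.

**Step 4: conclusion.** By Step 3, $\theta_i$ descends to $V_h(R')$. The descended function is lower semicontinuous, because $V_h(Y)\to V_h(R')$ is a closed surjection. It is also at most $\varphi_i$. Since $V_h(R')\to V_h(R)$ is open, it is at most the pullback of $(\varphi_i)_*$.

Now let $g\le\sum\varphi_i$ be a model function on $V_h(R)$. By (5.1) and (5.2), $g\le\sum\theta_i+d\varepsilon$ on $V_h(Y)$ for every $\varepsilon>0$. Hence $g\le\sum(\varphi_i)_*$. Take the supremum over $g$. ∎

## 6. Proof of Theorem C

The next proposition is the key step.

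**Proposition 6.1.** *Let $I$ be a finite group of automorphisms of $R$ fixing $h$. Assume that $R^I$ is complete local, that $R$ is finite over it, and that $R^I[1/h]$ is regular. Let $\mathfrak z$ be a prime such that $\gamma a-a\in\mathfrak z$ for all $\gamma\in I$ and $a\in R$.*

*Let $G$ be a model function on $V_h(R)$. If $\varphi=P(G)$ is continuous at every $v$ with $v(\mathfrak z)<\infty$, then $\varphi$ is continuous.*

*Proof.* Put $d=|I|$, $\rho(v)=v(\mathfrak z)$, $\theta=\varphi_*$ and
$$\delta=\sup(\varphi-\theta)<\infty.$$
We must show that $\delta=0$. By hypothesis, $\varphi=\theta$ on $\{\rho<\infty\}$.

For a function $g$, write $\bar g(v)=\frac1d\sum_{\gamma\in I}g(v\circ\gamma)$. The function $\rho$ is $I$-invariant, and points with $\rho=\infty$ are fixed by $I$. If $h^N\in\mathfrak a$ and $\rho(v)\ge N$, then $v(\mathfrak a)=v(\mathfrak a+\mathfrak z)$, and the ideal $\mathfrak a+\mathfrak z$ is $I$-stable. Hence each model function is $I$-invariant on $\{\rho\ge N\}$ for large $N$.

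Fix a point $p$ with $\rho(p)=\infty$, and fix $\varepsilon>0$. By compactness, semicontinuity and directedness, we can make the following choices in order.

1. A basic function $\psi_1\ge G$ with $\psi_1<\theta+\delta+\varepsilon$ everywhere.
2. An integer $N\ge1$ such that $G$ and $\psi_1$ are $I$-invariant on $\{\rho\ge N\}$. Put $\Sigma=\{N\le\rho\le N+1\}$. This set is compact, and $\varphi=\theta$ on it.
3. A basic function $\psi_2\ge G$ with $\psi_2<\theta+\varepsilon$ on $\Sigma$.
4. A model function $g$ with $G\le g\le\varphi$, such that $g\ge\psi_1-\delta-\varepsilon$ everywhere and $g\ge\psi_2-\varepsilon$ on $\Sigma$.

*Averaging.* The function $\bar g$ descends to a continuous function on $V_h(R^I)$. By Lemma 4.2 and Proposition 4.3, $P(\bar g)$ is continuous.

Since $G\le g\le P(G)$, we have $P(g)=\varphi$. Subadditivity gives $P(\bar g)\le\bar\varphi$. Now apply Proposition 5.2 to the conjugates of $G$:
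$$P(\bar g)\le(\bar\varphi)_*=\bar\theta.$$
As $p$ is fixed by $I$, there is a basic function $u$ with
$$u\ge\bar g,\qquad u(p)\le\theta(p)+\varepsilon.$$

*Gluing.* Put $\psi=\frac1d\psi_2+\frac{d-1}d\psi_1$. This function is basic and dominates $G$. Choose a rational number $\kappa$ with
$$\tfrac{d-1}d\,\delta+\varepsilon\le\kappa\le\tfrac{d-1}d\,\delta+2\varepsilon.$$

Let $v\in\Sigma$. In the average $\bar g(v)$, bound the term $\gamma=1$ from below by $\psi_2(v)-\varepsilon$. Bound each of the other terms from below by $\psi_1(v)-\delta-\varepsilon$, using the invariance of $\psi_1$. This gives
$$u+\kappa\ge\psi\quad\text{on }\Sigma.\tag{6.1}$$
The invariance of $G$ gives
$$u+\kappa\ge\bar g\ge G\quad\text{on }\{\rho\ge N\}.\tag{6.2}$$

The function $\max(0,N+1-\rho)$ equals $N+1-v(\mathfrak z+(h^{N+1}))$, so it is a model function. For a positive integer $C\ge\sup(\psi-u-\kappa)$, define the model function
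$$\chi=\min\big(\psi,\ u+\kappa+C\max(0,N+1-\rho)\big).$$
By (6.1) and the choice of $C$, we have $\chi=\psi$ on $\{\rho\le N+1\}$. On $\{\rho\ge N+1\}$, the function $\chi$ equals the basic function $\psi'=\min(\psi,u+\kappa)$.

Lemma 4.4 gives $P(\chi)=\chi$. By (6.2), $\chi\ge G$. Hence $\varphi\le\chi$, and
$$\varphi(p)\le u(p)+\kappa\le\theta(p)+\tfrac{d-1}d\,\delta+3\varepsilon.$$
Since $p$ and $\varepsilon$ were arbitrary, $\delta\le\frac{d-1}d\delta$. Therefore $\delta=0$. ∎

**Proof of Theorem C.** Let $h'$ be any nonzero multiple of $h$. Then $X$ is also a model for $h'$, and $E$ is vertical for $h'$. By §4, the restriction of $\Phi$ to $V_{h'}(R)$ is the envelope of the model function $v\mapsto v(E)$.

The function $\Phi$ is homogeneous under scaling of $v$. Also $0\le\Phi(v)\le n\,v(h')$ for some $n$, so $\Phi$ is continuous at every point with $v(h')=0$. Consequently,
$$\Phi\text{ is continuous on }\{v(h')<\infty\}\iff\Phi|_{V_{h'}(R)}\text{ is continuous}.\tag{6.3}$$

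Choose a regular subring $R_0\subset R$ by (Q1). By (6.3) and Lemma 4.2, we may replace $R$ by its normalization in a Galois closure over $\operatorname{Frac}R_0$, pulling back $E$ to the corresponding model. Thus we may assume $R_0=R^\Gamma$ for a finite group $\Gamma$.

Consider the semivaluations $v$ with $v(h)<\infty$ at which $\Phi$ is discontinuous. Let $Z\subset\operatorname{Spec}R$ be the Zariski closure of the set of their supports. Suppose $Z\ne\emptyset$, and let $\mathfrak z$ be the generic point of an irreducible component. Then $h\notin\mathfrak z$.

Let $I\subset\Gamma$ be the inertia group of $\mathfrak z$. By (Q4), there is $h_1\in R^I\setminus\mathfrak z$ such that $R^I[1/h_1]$ is regular. Choose $h_2\in R\setminus\mathfrak z$ vanishing on the other components of $Z$, and put
$$h'=h_1\prod_{\gamma\in I}\gamma(hh_2).$$
This is an $I$-invariant multiple of $h$. It is not in $\mathfrak z$, and $R^I[1/h']$ is regular.

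If $v\in V_{h'}(R)$ and $v(\mathfrak z)<\infty$, then the support of $v$ is not in $Z$. So $\Phi$ is continuous at $v$. Proposition 6.1 and (6.3) now show that $\Phi$ is continuous on $\{v(h')<\infty\}$. Hence $h'$ vanishes on $Z$, contradicting $h'\notin\mathfrak z$. ∎

## 7. Proofs of Theorems B and A

**Proof of Theorem B.** Replace the base ring by $H^0(X,\mathcal O_X)$ and localize at the image of $x$. Base ideals commute with this localization. We may thus assume that $\Lambda=H^0(X,\mathcal O_X)$ is an excellent local ring and that $x$ lies over its closed point.

Choose a multiple $L$ of $A$ such that $L-D$ is globally generated and
$$\mathcal R=\bigoplus_{j\ge0}H^0(X,jL)$$
is generated in degree one over $\Lambda$. Choose an effective divisor $B\sim L-D$ not containing $x$. For some $a\ge1$, choose $h\in H^0(X,aL-B)\subset\mathcal R_a$ not vanishing at $x$. Let $R$ be the completion of $\mathcal R$ at $\mathfrak n=\mathfrak m_\Lambda+\mathcal R_+$. By excellence, it is a normal domain.

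The blow-up of $\mathcal R_+$ is the total space $T=\operatorname{Spec}_X\bigoplus_{j\ge0}\mathcal O_X(jL)$. Let $E$ be the sum of the zero section and the pullback of $B$. Then
$$H^0(T,\mathcal O_T(-mE))=\bigoplus_{j\ge m}H^0(X,jL-mB)=:J_m,$$
and $h\in J_1$. The scheme $T\times_{\mathcal R}R$ is the blow-up of $\mathcal R_+R$, and it is normal by excellence. Flat base change and Theorem C show that
$$\Phi(w)=\inf_m w(J_mR)/m$$
is continuous on $\{w\in\operatorname{Val}(R):w(h)<\infty\}$.

For $t\ge1$, define semivaluations on $\mathcal R$ by
$$w_t\Big(\sum z_j\Big)=\min_j\big(t\,v(z_j)+j\big),\qquad w_\infty\Big(\sum z_j\Big)=\min\{j:z_j(x)\ne0\},$$
where $\min\emptyset=\infty$. Then $w_t\to w_\infty$ pointwise on $\mathcal R$ as $t\to\infty$.

All these semivaluations are at least $\eta=\min(1,v(\mathfrak m_\Lambda))>0$ on $\mathfrak n$. So their truncations at $n\eta$ factor through $\mathcal R/\mathfrak n^n$. They therefore extend to $R$, and $w_t\to w_\infty$ in $\operatorname{Val}(R)$. Also $w_t(h)=w_\infty(h)=a$.

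A section $s$ of $mD\sim mL-mB$ gives an element of $J_m$ of degree $m$, on which $w_t$ takes the value $m+t\,v(s)$. Since $v\|D\|=0$, we get $\Phi(w_t)\le1$ for every finite $t$. By continuity, $\Phi(w_\infty)\le1$.

Thus, given $\varepsilon>0$, there are integers $m\le j<(1+\varepsilon)m$ and a section of
$$jL-mB\sim mD+(j-m)L$$
that does not vanish at $x$. Hence $x\notin\mathbf B(D+\varepsilon L)$ for every rational $\varepsilon>0$. Since $L$ is a multiple of $A$, the theorem follows. ∎

**Proof of Theorem A.** We may assume that $S$ is affine. If $D$ is not pseudo-effective, both loci equal $X$. So assume that it is. Then neither locus contains the generic point.

Suppose that the center of $v$ is not in $\mathbf B_-(D/S)$. Then $v\|D+A\|=0$ for every $A$ in the definition, so $v_{\rm num}(D/S)=0$. Since $\mathbf B_-(D/S)$ is a union of closed sets, this gives $\operatorname{NNef}(D/S)\subset\mathbf B_-(D/S)$.

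Conversely, let $x\notin\operatorname{NNef}(D/S)$ be a non-generic point. The normalized blow-up of $\overline{\{x\}}$ provides a divisorial valuation $v$ with center $x$. Necessarily $v_{\rm num}(D/S)=0$.

Let $A$ be ample with $D+A$ $\mathbb Q$-Cartier. Write $A=A'+\varepsilon A_0$, where $A'$ is ample, $A_0$ is ample and Cartier, and $\varepsilon>0$ is rational. Then $D+A'$ is $\mathbb Q$-Cartier and $v\|D+A'\|=0$. Theorem B, applied to a Cartier multiple of $D+A'$, gives $x\notin\mathbf B(D+A)$. Therefore $x\notin\mathbf B_-(D/S)$. ∎

## References

* [An] Y. André, *La conjecture du facteur direct*, Publ. Math. IHÉS 127 (2018).
* [BBP] S. Boucksom, A. Broustet, G. Pacienza, *Uniruledness of stable base loci of adjoint linear systems via Mori theory*, Math. Z. 275 (2013).
* [BFJ] S. Boucksom, C. Favre, M. Jonsson, *Singular semipositive metrics in non-Archimedean geometry*, J. Algebraic Geom. 25 (2016).
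* [BJ] S. Boucksom, M. Jonsson, *Global pluripotential theory over a trivially valued field*, Ann. Fac. Sci. Toulouse 31 (2022).
* [CD] S. Cacciola, L. Di Biagio, *Asymptotic base loci on singular varieties*, Math. Z. 275 (2013).
* [ELMNP] L. Ein, R. Lazarsfeld, M. Mustață, M. Nakamaye, M. Popa, *Asymptotic invariants of base loci*, Ann. Inst. Fourier 56 (2006).
* [FN] J. E. Fornæss, R. Narasimhan, *The Levi problem on complex spaces with singularities*, Math. Ann. 248 (1980).
* [HH1] M. Hochster, C. Huneke, *Infinite integral extensions and big Cohen–Macaulay algebras*, Ann. of Math. 135 (1992).
* [HH2] M. Hochster, C. Huneke, *Comparison of symbolic and ordinary powers of ideals*, Invent. Math. 147 (2002).
* [HLS] C. Hacon, A. Lamarche, K. Schwede, *Global generation of test ideals in mixed characteristic and applications*, Algebraic Geometry 11 (2024).
* [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
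* [IT] S. Iyengar, R. Takahashi, *Annihilation of cohomology and strong generation of module categories*, IMRN (2016).
* [Iw] R. Iwane, *Non-nef loci in mixed characteristic*, arXiv preprint, September 2026.
* [Mur] T. Murayama, *The gamma construction and asymptotic invariants of line bundles over arbitrary fields*, Nagoya Math. J. 242 (2021).
* [Mus] M. Mustață, *The non-nef locus in positive characteristic*, Clay Math. Proc. 18 (2013).
* [Na] N. Nakayama, *Zariski-decomposition and abundance*, MSJ Memoirs 14 (2004).
* [Ra] M. Raynaud, *Anneaux locaux henséliens*, Lecture Notes in Math. 169 (1970).
* [Sa] K. Sato, *Stability of test ideals of divisors with small multiplicity*, Math. Z. 288 (2018).
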